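\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
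\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}

\begin{document}
\title{Primes of Frobenius Trace Zero on Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the analogue for abelian surfaces of Elkies' theorem on primes of Frobenius trace zero. We show that the Jacobian of a genus two curve over $\Qb$ has a good prime $p$ with $a_p=0$, provided that it is semistable and the curve has no real Weierstrass point. There are infinitely many such primes, unless one of them has Weil polynomial $(T^2-p)^2$ or $T^4+pT^2+p^2$. The result extends to number fields, and assumes nothing about endomorphisms or the size of the Galois image. The proof applies Hilbert reciprocity to Humbert divisors along Hecke orbits.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $A$ be an abelian variety over a number field $K$. For a prime $\pf$ of good reduction with norm $q$, denote by $P_\pf(T)$ the characteristic polynomial of Frobenius and by $a_\pf$ its trace. A basic question, going back to Lang and Trotter \cite{LT76} for elliptic curves, is whether
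\begin{equation}\label{eq:zero}
a_\pf=0
\end{equation}
holds for infinitely many $\pf$. If $K$ has a real place, there is no congruence obstruction, since complex conjugation has trace zero.

When $A$ is an elliptic curve and $K$ has a real place, Elkies answered the question affirmatively \cite{Elk87,Elk89}. His argument combines quadratic reciprocity with the location of the real roots of class polynomials. It has since been adapted to other one-dimensional moduli spaces, see e.g.\ \cite{Jao05,BG08,Shi26}.

Suppose now that $A$ is a principally polarized surface. For the Jacobian of a curve with good reduction at $\pf$, condition \eqref{eq:zero} says that the curve has exactly $q+1$ points modulo $\pf$. Conjectures and upper bounds for primes with a given trace in this setting can be found in \cite{Kat09,CDSS17}. In the other direction, arithmetic intersection theory shows that $A$ has infinitely many geometrically split reductions \cite{ST20,SSTT22,Tay24}, following the work of Charles \cite{Cha18}. This method produces extra endomorphisms modulo $\pf$, but it does not determine how Frobenius acts on them. We know of no published theorem that guarantees even one solution of \eqref{eq:zero} when $\End(A_{\overline K})=\Zb$.

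To state our result, call a real place of $K$ \emph{free} if the corresponding complex conjugation $c$ acts non-trivially on $A[2]$, and the Weil pairing of $x$ and $cx$ is trivial for all $x\in A[2]$. For a Jacobian, this holds when the curve has no real Weierstrass point at that place (see section \ref{sec:ex}). Call a good prime $\pf$ \emph{exceptional} if
\begin{equation}\label{eq:exc}
P_\pf(T)=(T^2-q)^2\quad\text{or}\quad P_\pf(T)=T^4+qT^2+q^2 .
\end{equation}
Such a prime is supersingular and satisfies \eqref{eq:zero}.

\begin{theorem}\label{thm:main}
Let $A$ be a semistable, principally polarized abelian surface over a number field, with an odd number of free real places. Then $a_\pf=0$ for at least one prime $\pf$ of good reduction. If $A$ has no exceptional prime, then $a_\pf=0$ for infinitely many $\pf$.
\end{theorem}

Over $\Qb$, this specializes as follows.

\begin{theorem}\label{thm:curve}
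Let $f\in\Qb[x]$ be a separable sextic without real roots, and suppose that the Jacobian of $y^2=f(x)$ is semistable. Then this Jacobian has a good prime $p$ with $a_p=0$. Either there are infinitely many such primes, or one of them is exceptional.
\end{theorem}

Exceptional primes can sometimes be excluded by a congruence. In the following case, this also removes most of the semistability assumption.

\begin{theorem}\label{thm:tors}
Let $f\in\Qb[x]$ be a separable sextic without real roots, and $A$ the Jacobian of $y^2=f(x)$. If $A(\Qb)$ contains $(\Zb/3\Zb)^2$ and $A$ is semistable at $3$, then $a_p=0$ for infinitely many primes $p$.
\end{theorem}

\begin{remark}
These results fall short of the full analogue of Elkies' theorem. For the surfaces in Theorem \ref{thm:main}, existence is unconditional, whereas infinitude is not proved in the presence of an exceptional prime. Remark \ref{rmk:exc} indicates where the argument stops.
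\end{remark}

\subsection*{Proof Strategy and Innovations}
If Frobenius anticommutes with an isogeny of the reduction, then its trace is zero. We look for such an isogeny among the symmetric endomorphisms parametrized by Humbert divisors. As in \cite{Elk87,Elk89}, a reciprocity law converts a sign at a real place into a new prime.

For elliptic curves, the action of Frobenius on a complex multiplication is governed by a Dirichlet character. For surfaces, it is governed by a non-constant double cover of the Humbert divisor. In section \ref{sec:rec}, we extend this cover to the whole moduli space by adding a level structure, chosen such that the primes dividing the level contribute nothing. Using Humbert divisors of odd discriminant ensures that every good prime which does contribute satisfies \eqref{eq:zero}.

We then fix the divisor and move the point through its Hecke orbit. For the Hecke operator of index $\ell_1\ell_2$, the archimedean term becomes a step function of $(\ell_1/\ell_2)^2$ with a jump at an irrational number (section \ref{subsec:arch}). The totally degenerate primes also give step functions, but their jumps are rational (section \ref{subsec:toric}). So the archimedean jump cannot be cancelled without a new prime of trace zero.

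\section{Preliminaries}
All abelian surfaces are principally polarized. We write $\Zb_{(2)}$ for the localization of $\Zb$ at $2$, and view quadratic norm residue symbols as elements of $\Fb_2$. A \emph{step function} is a function $\Rb_{>0}\to\Fb_2$ that is locally constant outside a finite set of break points.

\subsection{Special Endomorphisms}
For an abelian surface $B$ over a field $k$, let
\[
V(B)\subset\End(B_{\overline k})\otimes\Qb
\]
be the space of Rosati invariant elements of trace zero. Each $\lambda\in V(B)$ has $\lambda^2\in\Qb$, and this is a positive definite quadratic form with bilinear form $(\lambda,\mu)=\frac12(\lambda\mu+\mu\lambda)$. We call $\lambda$ \emph{odd} if $\frac{1+\lambda}2\in\End(B_{\overline k})\otimes\Zb_{(2)}$, and \emph{special} if $\frac{1+\lambda}2\in\End(B_{\overline k})$. For odd elements $\lambda=1+2x$ and $\mu=1+2y$, we have
\begin{equation}\label{eq:odd}
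(\lambda,\mu)=1+2(x+y+xy+yx)\in1+2\Zb_{(2)} .
\end{equation}

Similarly, for a symplectic module $H$ of rank $4$, let $V(H)$ be the module of self-adjoint endomorphisms of trace zero. If a similitude of $H$ with multiplier $q$ has eigenvalues $\alpha,q/\alpha,\beta,q/\beta$, then it acts on $V(H)$ by conjugation with eigenvalues
\begin{equation}\label{eq:eig}
1,\quad(\alpha/\beta)^{\pm1},\quad(\alpha\beta/q)^{\pm1}.
\end{equation}

For a good prime $\pf$ of $A$, denote by $A_\pf$ the reduction and by $g_\pf$ the action of Frobenius on $V(A_\pf)$. Let $\Sc(A)$ be the set of good primes $\pf$ such that $g_\pf^m\lambda=-\lambda$ for some $m\ge1$ and some odd $\lambda\in V(A_\pf)$.

\begin{lemma}\label{lemma:neg}
Let $\pf\in\Sc(A)$, with $m$ and $\lambda$ as above. Then $a_\pf=0$. If $\pf$ is not exceptional, then
\[
W_\pf:=\{\mu\in V(A_\pf):g_\pf\mu=-\mu\}
\]
contains $\lambda$ and has dimension at most $2$.
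\end{lemma}

\begin{proof}
Write $g=g_\pf$. If $m$ were even, then $\mu=g^{m/2}\lambda$ would satisfy $(\lambda,\mu)=(\mu,g^m\lambda)=-(\lambda,\mu)$, contradicting \eqref{eq:odd}. So $m$ is odd. The element $\lambda'=\sum_{i=0}^{m-1}(-g)^i\lambda$ is then odd, hence non-zero and invertible, and $g\lambda'=-\lambda'$. Thus the Frobenius endomorphism is conjugate to its negative, and $a_\pf=0$.

The roots of $P_\pf$ are therefore $\pm\alpha,\pm q/\alpha$, and \eqref{eq:eig} becomes $1,-1,-1,(-\alpha^2/q)^{\pm1}$. The number $\alpha^2/q$ has degree at most $2$. It is a root of unity of odd order exactly when its order is $1$ or $3$, which are the two cases in \eqref{eq:exc}. Otherwise, the only eigenvalue with $m$-th power $-1$ is $-1$ itself, with multiplicity $2$. Since $g$ is semisimple, this proves the second claim.
\end{proof}

\subsection{Auxiliary Primes}
We will use the following consequence of Kummer theory twice.

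\begin{lemma}\label{lemma:kummer}
Let $F$ be a number field, $a\ge1$, and $U\subset F^\times$ a finite set containing no root of unity. There is a set of rational primes $\ell$ of positive natural density such that $\ell$ splits completely in $F$ and, modulo a suitable prime above $\ell$, every $u\in U$ is a unit of order divisible by $2^a$.
\end{lemma}

\begin{proof}
By Kummer theory \cite{Rib79}, there is $j_0$ such that
\[
[F(\mu_{2^m},u^{1/2^j}):F(\mu_{2^m})]\ge2^{j-j_0}
\]
for all $u\in U$ and $j\le m$. Fix $j$ with $2^{j-j_0}>|U|$, and put $m=j+a$. A finite group is not the union of $|U|$ subgroups of index greater than $|U|$. So some automorphism over $F(\mu_{2^m})$ moves every $u^{1/2^j}$. By Chebotarev's theorem, applied after replacing $F$ with its Galois closure from the start, we obtain a set of primes $\ell\equiv1\bmod2^m$ of positive density, split in $F$, such that no $u\in U$ is a $2^j$-th power modulo a prime above $\ell$. The order of each $u$ is then divisible by $2^{m-j}$.
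\end{proof}

\subsection{Humbert Divisors}\label{subsec:hum}
Let $M\ge3$ be odd and square-free. Denote by $\Yc$ the smooth $\Zb[1/M]$-scheme classifying abelian surfaces $B$ with an isomorphism $\eta:(\Zb/M\Zb)^4\cong B[M]$ that is symplectic with respect to some primitive $M$-th root of unity. Let
\[
\Omega\subset V((\Zb/M\Zb)^4),\qquad\Omega(B)\subset V(B[M])
\]
be the sets of elements that are non-zero modulo every prime factor of $M$. The group $\Gamma:=\GSp_4(\Zb/M\Zb)\times\{\pm1\}$ acts on $\Xc:=\Yc\times\Omega$, where the first factor acts diagonally and the second one by the sign on $\Omega$. The quotient stack classifies pairs $(B,\pm\xi)$ with $\xi\in\Omega(B)$.

For $N\ge1$, consider the scheme over $\Xc$ classifying special endomorphisms $\lambda$ with $\lambda^2=N$ that induce $\xi$ on $B[M]$. It is finite and unramified over $\Xc$, hence \'etale locally a disjoint union of closed subschemes. Each of these is cut out by one equation $f_\lambda$, since the locus where a symmetric homomorphism $B\to B^\vee$ deforms is defined by $\binom{\dim B}2$ equations \cite[section 2.3]{Oor71}. We have $f_\lambda\neq0$, since a very general complex abelian surface has no special endomorphism. The local equations
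\begin{equation}\label{eq:ZN}
\prod_{\lambda^2=N,\ \lambda\equiv\xi}f_\lambda
\end{equation}
thus define a $\Gamma$-invariant effective Cartier divisor $Z_N$ on $\Xc$.

\begin{lemma}\label{lemma:pic}
Every infinite set of positive integers contains distinct $N_1,N_2$ such that $Z_{N_1}+Z_{N_2}$ is the divisor of a $\Gamma$-invariant section $s$ of $\Mc^{\otimes2}$, for a $\Gamma$-equivariant line bundle $\Mc$ on $\Xc$.
\end{lemma}

\begin{proof}
The unit group and the Picard group of a regular scheme of finite type over $\Zb$ are finitely generated \cite[Chapter 2, section 7]{Lan83}. By the exact sequence
\[
0\to H^1(\Gamma,\mathcal O(\Xc)^\times)\to\Pic^\Gamma(\Xc)\to\Pic(\Xc),
\]
so is the equivariant Picard group. Hence two of the $Z_N$ have the same class in $\Pic^\Gamma(\Xc)/2$.
\end{proof}

A pair $(B,\pm\xi)$ over a field $k$ of characteristic zero gives a $\Gamma$-torsor over $k$ with an equivariant map to $\Xc$. The pullback of $\Mc$ descends to a line over $k$. If the pair is not on the divisor of $s$, we therefore obtain a square class
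\begin{equation}\label{eq:value}
s(B,\pm\xi)\in k^\times/k^{\times2}.
\end{equation}

\section{Reciprocity Formula for Hecke Orbits}\label{sec:rec}
In this section and the next, we prove the following more precise result.

\begin{theorem}\label{thm:tech}
Let $A/K$ be as in Theorem \ref{thm:main}, and suppose that every complex conjugation in $\Gal(\overline K/K)$ acts trivially on $V(A)$. Then $\Sc(A)$ is infinite or contains an exceptional prime.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose a complex conjugation negates a non-zero $\lambda\in V(A)$. By Chebotarev's theorem, the same holds for Frobenius elements at a positive proportion of primes, and these have trace zero. In the remaining case, apply Theorem \ref{thm:tech} and Lemma \ref{lemma:neg}.
\end{proof}

From now on until the end of section \ref{sec:local}, we assume that $A$ satisfies the hypotheses of Theorem \ref{thm:tech}, and that \emph{$\Sc(A)$ is finite and contains no exceptional prime}. We will derive a contradiction.

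\subsection{Choice of the Level}
At a place $v$ of totally toric reduction, $A$ has a period lattice $X_v\cong\Zb^2$, with a positive definite integral monodromy pairing $Y_v$. The local Galois group acts on $X_v$ through a finite cyclic group, generated by the image $\phi_v$ of Frobenius, and preserves $Y_v$. For all $n\ge1$, there is an exact sequence
\begin{equation}\label{eq:tors}
0\to\Hom(X_v,\mu_n)\to A[n]\to\tfrac1nX_v/X_v\to0 .
\end{equation}
Let $\Sigma$ be the set of such places where $\phi_v$ has trace zero. For $v\in\Sigma$, the element $\phi_v$ is a reflection or has order $4$.

\begin{proposition}\label{prop:level}
There is an odd square-free $M\ge3$, prime to all bad places, with the following property. Let $v$ be a bad place or a place dividing $M$. If an element of the Weil group at $v$ negates some $\xi\in\Omega(A)$, then $v\in\Sigma$ and this element induces an odd power of Frobenius.
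\end{proposition}

\begin{proof}
We take $M=q_0q_1q_2$ with distinct primes $q_i>3$, not lying below any bad place. Choose $q_0$ split completely in $K(A[3])$, and $q_1,q_2$ split completely in $K(A[q_0])$. The decomposition groups above $q_1$ and $q_2$ then act trivially on $A[q_0]$, so they negate no element of $\Omega(A)$.

Let $v$ be a bad place or a place above $q_0$. By semistability, inertia at $v$ acts unipotently on $T_\ell A$ for $v\nmid\ell$, and the eigenvalues of Frobenius are algebraic numbers independent of $\ell$ \cite[Exp.\ IX]{SGA7}. We list the roots of unity among the numbers \eqref{eq:eig}.
\begin{itemize}
\item If $v\mid q_0$, all eigenvalues are congruent to $1$ modulo $3$, so the only root of unity is $1$.
\item If $v$ has toric rank one, four eigenvalues have absolute value $(\mathrm Nv)^{\pm1/2}$, and the fifth is $1$.
\item If $v$ has toric rank two, the roots of unity are $1$ and the two ratios of the eigenvalues of $\phi_v\in\GL_2(\Zb)$. These ratios equal $-1$ if $v\in\Sigma$, and have order $1$ or $3$ otherwise.
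\end{itemize}
Let $U$ be the set of all remaining eigenvalues at these places, and $2^a$ the exact power of $2$ dividing $|\GL_5(\Fb_{q_1})|$. By Lemma \ref{lemma:kummer}, we can choose $q_2$ such that all $u\in U$ have order divisible by $2^{a+1}$ modulo a prime above $q_2$.

Suppose a Weil group element inducing the $m$-th power of Frobenius negates $\xi$. Then it has the eigenvalue $-1$ on both $V(A[q_1])$ and $V(A[q_2])$. The first condition forces $2^a\nmid m$. So $u^m\neq-1$ modulo the prime above $q_2$, for all $u\in U$. The eigenvalue $-1$ on $V(A[q_2])$ must therefore come from a root of unity. By the list above, $v\in\Sigma$ and $m$ is odd.
\end{proof}

\subsection{Choice of the Divisor}\label{subsec:div}
Consider the following finitely many positive definite quadratic spaces over $\Qb$, each with the form $\lambda\mapsto\lambda^2$:
\begin{enumerate}
\item the spaces $W_\pf$ for $\pf\in\Sc(A)$;
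\item for $v\in\Sigma$, the space of trace zero endomorphisms of $X_v\otimes\Qb$ that are self-adjoint for $Y_v$;
\item the space $V(A)$.
\end{enumerate}
They all have dimension at most $2$. For (1), this is Lemma \ref{lemma:neg}. For (3), note that the elements of $V(A)$ commute with a complex conjugation $c$. Restricting them to the $c$-invariant part of $H_1(A(\Cb),\Rb)$ embeds $V(A)\otimes\Rb$ into the space of trace zero $2\times2$ matrices, which has signature $(2,1)$.

Each of these spaces thus embeds into a form $u(x^2+dy^2)$ with positive integers $u,d$. A prime $r\equiv-1\bmod4d$ with $r\nmid u$ occurs to an even power in every non-zero value of this form. So there are infinitely many integers $N=rr'$ prime to $M$, with distinct primes $r\equiv r'\equiv3\bmod4$, that are represented by none of the spaces (1)--(3).

Among these integers, fix $N_1,N_2$ and a section $s$ as in Lemma \ref{lemma:pic}.

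\subsection{The Formula}
By Lemma \ref{lemma:kummer}, there is a set $\Pc$ of primes $\ell$ of positive natural density, not lying below any bad place, such that
\begin{equation}\label{eq:P}
\begin{gathered}
\ell\text{ is the norm of a Gaussian integer congruent to }1\bmod4M,\\
\text{the order of }\mathrm Nv\bmod\ell\text{ is divisible by }8\text{ for all }v\in\Sigma.
\end{gathered}
\end{equation}
For the first condition, take $F$ to be the ray class field of $\Qb(i)$ modulo $4M$.

Let $n=\ell_1\ell_2$ with distinct $\ell_1,\ell_2\in\Pc$. For a maximal isotropic subgroup $C\subset A[n]$, the quotient $A/C$ has a principal polarization whose pullback is $n$ times that of $A$. We identify $\Omega(A/C)$ with $\Omega(A)$. Let $L\subset L'$ be the \'etale $K$-algebras corresponding to the Galois sets of all pairs $(C,\pm\xi)$ and $(C,\xi)$ respectively, with $\xi\in\Omega(A)$. Then $L'/L$ is quadratic.

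Since $V(A)$ represents neither $N_1$ nor $N_2$, the values \eqref{eq:value} at the pairs $(A/C,\pm\xi)$ define an element $s_n\in L^\times/L^{\times2}$. For a place $v$ of $K$, put
\[
I_v(n):=\sum_{w\mid v}(s_n,L'/L)_w\in\Fb_2,
\]
where $w$ runs over the places of $L$ above $v$. Hilbert's reciprocity law gives us
\begin{equation}\label{eq:rec}
\sum_vI_v(n)=0 .
\end{equation}

\section{Computing the Local Terms}\label{sec:local}
For a step function $\rho$ and $y>0$, it is convenient to write
\[
(T_n\rho)(y):=\sum_{\epsilon_1,\epsilon_2\in\{\pm1\}}\rho\bigl(y\,\ell_1^{2\epsilon_1}\ell_2^{2\epsilon_2}\bigr).
\]

\subsection{Archimedean Part}\label{subsec:arch}
Let $B$ be an abelian surface over $\Rb$. Denote by $H=H_1(B(\Cb),\Zb)$ its symplectic lattice, by $J$ the complex structure on $H_\Rb$, and by $c$ the involution induced by complex conjugation. Then $c$ negates the symplectic form and anticommutes with $J$. Its eigenspaces $H^\pm\subset H_\Rb$ are Lagrangian.

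Extend a basis $e_1,e_2$ of $H\cap H^+$ to a symplectic basis $e_1,e_2,f_1',f_2'$ of $H$. Then
\[
cf_j'=-f_j'+\sum_km_{jk}e_k
\]
for an integral symmetric matrix $m$. A change of basis can alter $m$ by any even symmetric matrix, and by any congruence under $\GL_2(\Zb)$. So the isomorphism class of $(H,c)$, which we call the \emph{type} of $B$, is determined by the action of $c$ on the symplectic space $B[2]$. In the free case, we can take $m=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

The vectors $f_j:=f_j'-\frac12\sum_km_{jk}e_k$ form the basis of $H^-$ dual to $e_1,e_2$. We have $Je_j=\sum_kY_{jk}f_k$ with $Y$ symmetric and positive definite, and every such $Y$ occurs. Thus the surfaces of a given type are parametrized by the connected cone $\Dc$ of these matrices. The number
\[
y(B):=\det Y
\]
is the determinant of the form $\langle x,Jx'\rangle$ on $H\cap H^+$, and depends only on $B$.

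The elements of $V(H_\Qb)$ anticommuting with $c$ are the maps
\[
\lambda_{a,b}:\quad e_1\mapsto af_2,\quad e_2\mapsto-af_1,\quad f_1\mapsto-be_2,\quad f_2\mapsto be_1
\]
with $a,b\in\Qb$, and $\lambda_{a,b}^2=ab$.

\begin{lemma}\label{lemma:walls}
If $B$ is not of free type, then no $\lambda_{a,b}$ lies in $1+2\End(H)$. If $B$ is of free type, then $\lambda_{a,b}\in1+2\End(H)$ if and only if $(a,b)=(2a',b'/2)$ with odd integers $a'\equiv b'\bmod4$.
\end{lemma}

\begin{proof}
Suppose $\lambda=2\varphi-1$ anticommutes with $c$, where $\varphi\in\End(H)$. Then $c\varphi c=1-\varphi$, so $c\not\equiv1\bmod2$. Moreover $\lambda c$ is self-adjoint, which gives $\langle x,cx\rangle\equiv\langle x,\lambda cx\rangle=0\bmod2$. Hence the type is free. In that case $f_1=f_1'-e_2/2$ and $f_2=f_2'-e_1/2$, so
\begin{align*}
\lambda_{a,b}e_1&=af_2'-\tfrac a2e_1,&\lambda_{a,b}f_1'&=-\tfrac a2f_1'+(\tfrac a4-b)e_2,\\
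\lambda_{a,b}e_2&=-af_1'+\tfrac a2e_2,&\lambda_{a,b}f_2'&=\tfrac a2f_2'-(\tfrac a4-b)e_1.
\end{align*}
The second claim can be read off from these formulas.
\end{proof}

Define the finite set
\[
\Wc:=\{a'/b':a',b'\in\Zb_{>0},\ a'b'\in\{N_1,N_2\}\}.
\]
It is non-empty and stable under inversion. As $N_1$ and $N_2$ are square-free, each element of $\Wc$ comes from exactly one pair $(a',b')$.

\begin{proposition}\label{prop:arch}
There is a step function $\rho$, which changes its value exactly at the points of $4\Wc$, such that for every archimedean place $v$
\[
I_v(n)=\begin{cases}(T_n\rho)(y_v)&\text{if }v\text{ is real and free},\\0&\text{otherwise}.\end{cases}
\]
Here $y_v:=y(A\otimes_KK_v)$, and this number is irrational.
\end{proposition}

\begin{proof}
Parametrize the Siegel upper half space by the Lagrangian planes spanned by $z_j=e_j+\sum_k\tau_{jk}f_k$, so that $\Dc$ is the locus $\tau=iY$. An element $\lambda\in V(H_\Qb)$ preserves this plane if and only if
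\[
f_\lambda(\tau):=-\langle\lambda z_1,z_2\rangle
\]
vanishes, and this is the local equation of its deformation locus. Write $\lambda=\lambda_{a,b}+\lambda^+$ with $\lambda^+$ commuting with $c$. Then
\begin{equation}\label{eq:f}
f_\lambda(iY)=a-b\det Y+i\,l(\lambda^+,Y)
\end{equation}
for a real bilinear form $l$. In particular, if $y_v$ were rational, then $\lambda_{y_v,1}$ would be an element of $V(A)$ negated by $c$. This is excluded by hypothesis.

Fix a type and $\xi\in\Omega(B)$ with $c\xi c=-\xi$. As $Y$ varies in $\Dc$, the pairs $(B_Y,\pm\xi)$ are defined over $\Rb$, and $\Mc$ descends to a real line bundle on $\Dc$. In a local real frame, $s$ is a real function equal to a nowhere vanishing function times the product \eqref{eq:ZN} for $N_1$ and $N_2$. The involution $\lambda\mapsto-c\lambda c$ permutes the $\lambda$ in this product, and replaces $f_\lambda(iY)$ with its complex conjugate by \eqref{eq:f}. Its orbits of length two therefore contribute non-negative factors. Since $\Dc$ is connected, we conclude that wherever $s$ does not vanish,
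\[
\operatorname{sgn}s(B_Y,\pm\xi)=\kappa\prod\operatorname{sgn}(a-b\det Y)
\]
for a constant $\kappa=\pm1$. The product is over the finitely many $\lambda_{a,b}\in1+2\End(H)$ with $ab\in\{N_1,N_2\}$ that induce $\xi$.

Let $\rho(B)\in\Fb_2$ be the number of classes $\pm\xi$ with $c\xi c=-\xi$ and $s(B,\pm\xi)<0$. Since $N_1N_2$ is prime to $M$, each pair $\pm\lambda_{a,b}$ as above contributes one factor for exactly one class. By Lemma \ref{lemma:walls}, $\rho(B)$ is constant on each non-free type. On the free type, it is a function $\rho(y(B))$ that changes its value exactly at the points of $4\Wc$.

For a real place $v$, we have $I_v(n)=\sum_C\rho(A/C)$, summed over the $c$-stable $C$. Each $A/C$ has the same type as $A$, because $n$ is odd. The $\ell_i$-part of $C$ is determined by its $c$-invariant part, which can be any subspace of $\Fb_{\ell_i}^2$. If this subspace has dimension $d_i$, then
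\[
y(A/C)=y_v\,\ell_1^{2-2d_1}\ell_2^{2-2d_2}.
\]
There are $1$, $\ell_i+1$, $1$ choices with $d_i=0,1,2$ respectively. As $\ell_i+1$ is even, only four terms remain modulo $2$. They give $(T_n\rho)(y_v)$ in the free case, and cancel otherwise. Complex places contribute nothing.
\end{proof}

\subsection{Non-archimedean Part I}
We next treat all finite places outside $\Sigma$.

\begin{proposition}\label{prop:good}
If $v\notin\Sigma$ is a finite place, then $I_v(n)=0$.
\end{proposition}

\begin{proof}
If $v$ is bad or divides $M$, then all places $w\mid v$ split in $L'$ by Proposition \ref{prop:level}, since the Weil group is dense in the decomposition group.

Let $v=\pf\nmid M$ be good, possibly dividing $2n$. Let $w\mid\pf$ correspond to a pair $(B,\pm\xi)$ over $L_w$, with $B=A/C$. This pair extends to the valuation ring of $L_w$, and $L'/L$ is unramified at $w$. Suppose the symbol at $w$ is non-trivial. Then the Frobenius element $\sigma$ of $L_w$ negates $\xi$, and $\ord_w(s_n)$ is odd.

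Over the completed maximal unramified extension of $L_w$, our pair lifts to an integral point of $\Xc$. By \eqref{eq:ZN}, we have
\[
\ord_w(s_n)\equiv\sum_\lambda i(\lambda)\bmod2 .
\]
Here $\lambda$ runs over the special endomorphisms of the reduction of $B$ that induce $\xi$ and satisfy $\lambda^2\in\{N_1,N_2\}$, and $i(\lambda)$ is the largest $i$ such that $\frac{1+\lambda}2$ lifts modulo the $i$-th power of the maximal ideal. The map $\lambda\mapsto-\sigma\lambda$ permutes these elements and preserves $i(\lambda)$. It must have an orbit of odd length $d$, and an element of this orbit satisfies $\sigma^d\lambda=-\lambda$.

The reduction of the isogeny $A\to B$ is defined over the residue field of $w$, has odd degree, and respects the Rosati involutions. So it turns $\lambda$ into an odd element of $V(A_\pf)$ that is negated by a power of $g_\pf$. Thus $\pf\in\Sc(A)$, and $W_\pf$ represents $N_1$ or $N_2$ by Lemma \ref{lemma:neg}. This contradicts the choice in section \ref{subsec:div}.
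\end{proof}

\begin{remark}\label{rmk:exc}
At an exceptional prime, $g_\pf^3$ negates a positive definite space of dimension $4$. Such a space represents every positive rational number, so it cannot be avoided as in section \ref{subsec:div}. This is the only reason for excluding exceptional primes.
\end{remark}

\subsection{Non-archimedean Part II}\label{subsec:toric}
Fix $v\in\Sigma$, write $X,Y,\phi$ for $X_v,Y_v,\phi_v$, and let $\val$ be the valuation of $\overline{K_v}$ that is normalized on $K_v$. On an extension of $K_v$ with odd ramification index, it induces a map from square classes to $\Zb_{(2)}/2\Zb_{(2)}=\Fb_2$.

Fix a primitive $M$-th root of unity in $\overline{K_v}$. A \emph{marking} of a totally degenerate abelian surface $B$ is a basis of its period lattice, together with an isotropic splitting of the sequence \eqref{eq:tors} for $B[M]$. A marking gives a level $M$ structure, and turns the monodromy pairing, measured with $\val$, into a positive definite matrix $Y_B$.

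For an integral $2\times2$ matrix $\lambda$ with $\lambda^2\in\{N_1,N_2\}$, we call the set of positive definite forms for which $\lambda$ is self-adjoint a \emph{wall}. As $N_1,N_2$ are not squares, $\lambda$ has trace zero, and the walls correspond to the lifts of finitely many closed geodesics on the modular surface. Only finitely many of them meet the standard fundamental domain. So we can fix a smooth, projective, $\GL_2(\Zb)$-admissible cone decomposition in which every wall is a union of cones.

\begin{lemma}\label{lemma:PL}
For every $\xi\in\Omega$ and every cone $\delta$ of the decomposition, there is a linear form $\psi_{\delta,\xi}$ in the matrix entries, with coefficients in $\frac1M\Zb$, with the following property. Let $B$ be a marked, totally degenerate abelian surface over a finite extension of $K_v$ with odd ramification index. If $Y_B$ lies in the relative interior of $\delta$ and on no wall, then
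\[
\val s(B,\pm\xi)\equiv\psi_{\delta,\xi}(Y_B)\bmod2 .
\]
\end{lemma}

\begin{proof}
We use the following properties of the toroidal compactification $\overline\Yc$ attached to the decomposition \cite[Chapter IV, sections 5--6]{FC90}. It is smooth and proper over $\Zb[1/M]$. A marked, totally degenerate surface over a complete discrete valuation field specializes to the stratum of the cone containing $Y_B$ in its relative interior. The boundary divisors through this stratum are defined by monomials in the $M$-th roots of the periods.

Extend $\Mc$ to a line bundle on $\overline\Yc\times\Omega$. The divisor of $s$ is then the closure $\overline Z$ of $Z_{N_1}+Z_{N_2}$ plus an integral combination of boundary divisors. The boundary contributes a linear form $\psi_{\delta,\xi}(Y_B)$ of the required kind. It remains to show that $B$ does not specialize to a point of $\overline Z$.

If it did, this point would also be the specialization of a point $B'$ of $Z_{N_1}+Z_{N_2}$ over some complete discrete valuation field. For a suitable basis, the monodromy pairing of $B'$ lies in the relative interior of $\delta$. The special endomorphism of $B'$ acts on its period lattice and is self-adjoint for this pairing. So the relative interior of $\delta$ meets a wall, and is therefore contained in it. This contradicts the assumption on $Y_B$.
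\end{proof}

\begin{proposition}\label{prop:toric}
For $v\in\Sigma$, there are $y_v\in\Qb_{>0}$ and a step function $\rho_v$ with rational break points, both independent of $n$, such that $I_v(n)=(T_n\rho_v)(y_v)$.
\end{proposition}

\begin{proof}
We first reduce to the fixed points of a Sylow subgroup, as in Smith theory (cf.\ \cite{TV16}). Inertia acts unipotently on $A[Mn]$, so $K_v(A[Mn])/K_v$ has odd ramification index. Let $\theta$ be the pro-$2$ part of a fixed Frobenius lift in $\Gal(\overline{K_v}/K_v)$. Its image generates a Sylow $2$-subgroup of the Galois group of this extension.

Every place $w\mid v$ is unramified in $L'$, so $I_v(n)$ is the sum of $\ord_w(s_n)$ over the inert places. By Proposition \ref{prop:level}, these correspond to Galois orbits of pairs $(C,\pm\xi)$ of odd length. An orbit of odd length contains an odd number of fixed points of $\theta$, and an orbit of even length contains none. The place through a fixed point is inert if and only if $\theta$ negates $\xi$. Therefore,
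\begin{equation}\label{eq:smith}
I_v(n)=\sum_{\theta C=C}\ \sum_{\pm\xi:\ \theta\xi=-\xi}\val s(A/C,\pm\xi).
\end{equation}

Next, we determine the $\theta$-stable $C$. Let $\ell\in\Pc$. The element $\theta$ acts on $X$ as $\phi$, with eigenvalues $\pm\alpha$, where $\alpha^2=\pm1$. By \eqref{eq:P}, it acts on $\mu_\ell$ by a scalar $\chi\in\Fb_\ell^\times$ of order at least $8$. So its eigenvalues $\pm\alpha,\pm\chi/\alpha$ on $A[\ell]$ are distinct elements of $\Fb_\ell$. There are thus exactly four $\theta$-stable maximal isotropic subgroups of $A[\ell]$. Their images in $\frac1\ell X/X$ are zero, the whole group, and the two eigenlines of $\phi$. We can write these images as $\gamma^{-1}X/X$ with
\[
\gamma\in\{1,\ell,\beta,\beta'\}\subset\Zb[\phi],\qquad\gamma\equiv1\bmod2M .
\]
If $\phi$ is a reflection, then $\beta,\beta'=1+\frac{\ell-1}2(1\pm\phi)$. If $\phi$ has order $4$, then $\beta,\beta'\in\Zb[\phi]\cong\Zb[i]$ are the Gaussian integer in \eqref{eq:P} and its conjugate.

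The sixteen subgroups $C$ in \eqref{eq:smith} thus correspond to products $\gamma=\gamma_1\gamma_2$ of such elements for $\ell_1$ and $\ell_2$. The surface $A/C$ has period lattice $\gamma^{-1}X$ with monodromy pairing $nY$. Fix a marking of $A$. We mark $A/C$ by applying $\gamma^{-1}$ to the basis and transporting the splitting. Since $\gamma\equiv n\equiv1\bmod M$, the isogeny $A\to A/C$ respects the resulting level structures. So $\xi$ corresponds to the same element of $\Omega$ for all $n$ and $C$. Moreover,
\[
Y_{A/C}=n\,{}^t\gamma^{-1}Y\gamma^{-1}\equiv Y\bmod2\Zb_{(2)} .
\]
This form lies on no wall, as the space (2) in section \ref{subsec:div} represents neither $N_1$ nor $N_2$. By Lemma \ref{lemma:PL}, the inner sum in \eqref{eq:smith} equals
\[
\Psi(\delta):=\sum_{\pm\xi:\ \theta\xi=-\xi}\psi_{\delta,\xi}(Y)\bmod2,
\]
where $\delta$ is the cone containing $Y_{A/C}$ in its relative interior, and we have fixed a representative $\xi$ of each class.

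If $\phi$ has order $4$, all sixteen forms $Y_{A/C}$ are proportional to $Y$. Hence $I_v(n)=0$, and we take $\rho_v=0$ and $y_v=1$.

If $\phi$ is a reflection, let $x_\pm\in X$ be eigenvectors. The rays of $\phi$-invariant positive definite forms $Y'$ are parametrized by
\[
r(Y'):=Y'(x_+,x_+)/Y'(x_-,x_-).
\]
The closure of their union is a rational polyhedral cone, so it is covered by finitely many cones of the decomposition. Therefore $\Psi$ defines a step function $\rho_v$ of $r$ with rational break points. Put $y_v=r(Y)$. The choices $\gamma_i=1$ and $\gamma_i=\ell_i$ give the same ray, and their contributions cancel. The other two choices multiply $r$ by $\ell_i^{\pm2}$. This proves the formula.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tech}}
Let $\Sigma_\infty$ be the set of free real places, and define step functions
\[
R_\infty(t):=\sum_{v\in\Sigma_\infty}\bigl(\rho(y_vt)+\rho(y_v/t)\bigr),\qquad
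R_0(t):=\sum_{v\in\Sigma}\bigl(\rho_v(y_vt)+\rho_v(y_v/t)\bigr).
\]
For $n$ large, the terms of $T_n\rho$ and $T_n\rho_v$ with $\epsilon_1=\epsilon_2$ no longer depend on $n$. So \eqref{eq:rec} and Propositions \ref{prop:arch}, \ref{prop:good} and \ref{prop:toric} show that $R_\infty+R_0$ takes the same value at all points $t=(\ell_1/\ell_2)^2$ with distinct, sufficiently large $\ell_1,\ell_2\in\Pc$. These points are dense in $\Rb_{>0}$, because $\Pc$ has positive natural density. Hence $R_\infty$ and $R_0$ have the same jumps. All jumps of $R_0$ are rational.

We record the jumps of $R_\infty$ as an element of the group ring $\Fb_2[\Rb_{>0}]$. Since $\Wc$ is stable under inversion, this element is
\begin{equation}\label{eq:jumps}
\Bigl(\sum_{u\in\Wc}[u]\Bigr)\Bigl(\sum_{v\in\Sigma_\infty}\bigl([4/y_v]+[y_v/4]\bigr)\Bigr).
\end{equation}
The first factor is non-zero. In the second factor, exactly one of the two terms for each $v$ is supported in $(1,\infty)$, as $y_v\neq4$. Since $|\Sigma_\infty|$ is odd, this factor is non-zero as well. The group ring of an ordered group has no zero divisors, so $R_\infty$ has a jump. By \eqref{eq:jumps}, the jump occurs at a rational multiple of some $y_v^{\pm1}$, which is irrational by Proposition \ref{prop:arch}. This contradiction completes the proof.\qed

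\section{Curves of Genus Two}\label{sec:ex}
We now specialize to Jacobians over $\Qb$.

\begin{proof}[Proof of Theorem \ref{thm:curve}]
The group $A[2]$ consists of the even subsets of the six roots of $f$, modulo complements, with the pairing $|x\cap x'|\bmod2$. Complex conjugation $c$ permutes the roots without fixed points. So it acts non-trivially on $A[2]$, and the $c$-stable set $x\cap cx$ has even size for every $x$. Thus the real place of $\Qb$ is free, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tors}]
As in the proof of Theorem \ref{thm:main}, we can suppose that complex conjugation $c$ acts trivially on $V(A)$. The given subgroup $(\Zb/3\Zb)^2$ is isotropic, since $\mu_3\not\subset\Qb$. So $A[3]$ is an extension of $\mu_3^2$ by $(\Zb/3\Zb)^2$, and $\Qb(A[3])/\Qb(\mu_3)$ has $3$-power degree.

Let $K\subset\Qb(A[3])$ be the fixed field of $c$. It has odd degree, hence an odd number of real places, all of which are free. The extension $K(A[3])=K(\mu_3)$ of $K$ is unramified at the finite places away from $3$. By Raynaud's criterion \cite[Exp.\ IX, Prop.\ 4.7]{SGA7}, $A_K$ is semistable at these places. It is semistable above $3$ by assumption.

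We claim that $A_K$ has no exceptional prime. If $\pf\nmid3$, then
\[
P_\pf(T)\equiv(T-1)^2(T-q)^2\bmod3,
\]
whereas both polynomials in \eqref{eq:exc} are congruent to $(T^2-q)^2$. These differ for $q\equiv\pm1\bmod3$. If $\pf\mid3$ were exceptional, then $A$ would have good supersingular reduction over $\Qb_3$, so $A(\Fb_3)$ would have no point of order $3$. This is impossible, as the torsion subgroup of $A(\Qb_3)$ injects into $A(\Fb_3)$ \cite[Appendix]{Kat81}.

By Theorem \ref{thm:tech}, the set $\Sc(A_K)$ is infinite. By definition, all but finitely many of its elements lie above primes in $\Sc(A)$. Lemma \ref{lemma:neg} shows that $a_p=0$ for these primes.
\end{proof}

\end{document}
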